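\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Reg}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Fb}{\bar F}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Bigl\langle #1\Bigr\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{The Busemann process of a planar directed polymer moves only by jumps}
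\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the directed polymer on $\Z^2$ at any temperature, zero included. The i.i.d.\ weights have all moments and an almost everywhere continuous density, and are otherwise arbitrary. We prove that the Busemann process is a pure jump process in the direction parameter. Its discontinuities are therefore dense away from the linear segments of the shape function. Such discontinuities were found in exactly solvable models, among them the KPZ equation, and were predicted to be universal. At positive temperature we show that the first-step probabilities of the extremal semi-infinite polymer measures form a Lebesgue null set. At zero temperature we show that every competition interface points in a direction of discontinuity, and that semi-infinite geodesics are unique in all directions of continuity simultaneously. Nothing is assumed about the shape function.
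\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Discontinuities of the Busemann process}
Let $(\omega_x)_{x\in\Z^2}$ be i.i.d.\ real weights and let $\beta\in(0,\infty]$. The free energy of the directed polymer is
\begin{equation}\label{eq:L}
\mathcal L_{x,y}=\frac1\beta\log\sum_{\gamma:x\to y}\exp\Bigl(\beta\sum_{z\in\gamma\setminus\{y\}}\omega_z\Bigr),
\end{equation}
where $\gamma$ ranges over up-right lattice paths. For $\beta=\infty$ it is the maximal weight of a path, and the model is last-passage percolation (LPP). Our standing assumption is that
\begin{equation}\label{eq:H}
\text{$\omega_0$ has moments of all orders and a density that is continuous Lebesgue almost everywhere.}
\end{equation}
Gaussian, uniform, exponential, gamma and log-gamma weights are examples.

We identify the direction $(v,1-v)$ with $v\in(0,1)$. The shape function
\[
\Lambda(v)=\lim_{t\to\infty}t^{-1}\mathcal L_{0,(\lfloor vt\rfloor,\,t-\lfloor vt\rfloor)}
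\]
is concave. The \emph{Busemann process} $\{B^{v\pm}(x,y):v\in(0,1),\ x,y\in\Z^2\}$ extends to all directions at once the limits of $\mathcal L_{x,z}-\mathcal L_{y,z}$ as $z\to\infty$ in direction $v$. Each $B^{v\pm}$ is an eternal solution of the lattice version of the KPZ equation. Across a lattice edge the process is monotone in $v$, and the sign distinguishes its right-continuous and left-continuous versions. Appendix \ref{app} lists the properties that we use. Let
\[
\Xi=\{v\in(0,1):B^{v-}\ne B^{v+}\}.
\]
This set is countable, and it contains a given direction of differentiability of $\Lambda$ with probability zero.

Groathouse, Rassoul-Agha, Sepp\"al\"ainen and Sorensen \cite{GRSS} computed the law of the Busemann process of the KPZ equation and deduced that its discontinuities are dense. They predicted that discontinuities occur throughout the $1+1$ dimensional KPZ class on noncompact spaces, and asked for a proof that does not depend on an explicit law. Our main theorem proves this for the lattice model, in the strong form that the process has no continuous part.

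\begin{theorem}\label{thm:main}
Assume \eqref{eq:H} and let $\beta\in(0,\infty]$. Almost surely, for all $x,y\in\Z^2$ and $0<v_1<v_2<1$,
\[
B^{v_2+}(x,y)-B^{v_1+}(x,y)=\sum_{v\in\Xi\cap(v_1,v_2]}\bigl(B^{v+}(x,y)-B^{v-}(x,y)\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:dense}
Almost surely, $\Xi$ meets every open interval on which $\Lambda$ is not affine. If $v\in\Xi$ and $\Lambda$ is differentiable at $v$, then $B^{v-}$ and $B^{v+}$ are distinct eternal solutions with the same asymptotic slope along antidiagonals.
\end{corollary}

The second statement is the failure of the one force--one solution principle at $v$. For $\beta=\infty$ the shape function is differentiable everywhere \cite{JRSb}, so the statement applies to all of $\Xi$. For $\beta<\infty$ we neither assume nor prove differentiability. Any corners of $\Lambda$ belong to $\Xi$.

\subsection{Semi-infinite polymer measures and geodesics}
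Let $\beta<\infty$. A \emph{Gibbs measure} is a law on semi-infinite up-right paths from the origin under which, given the path from any time on, the earlier part is a point-to-point polymer. At positive temperature, Theorem \ref{thm:main} follows from a result on the extreme points of this convex set.

\begin{theorem}\label{thm:gibbs}
Assume \eqref{eq:H} and let $\beta<\infty$. Almost surely, the set
\[
\bigl\{\Pi(\text{the first step is }e_1):\ \Pi\text{ is an extremal Gibbs measure}\bigr\}
\]
has Lebesgue measure zero.
\end{theorem}

Without disorder this set is all of $[0,1]$, by de Finetti's theorem. Theorem \ref{thm:gibbs} holds however weak the disorder is.

At zero temperature we obtain the following statement, conjectured in \cite[Remark 4.5]{JRSc}. The \emph{face} of $v$ is the set $\{v':\Lambda'(v')=\Lambda'(v)\}$.

\begin{theorem}\label{thm:ties}
Assume \eqref{eq:H} and let $\beta=\infty$. Almost surely, $B^{v\pm}(x,x+e_1)\ne B^{v\pm}(x,x+e_2)$ for all $x\in\Z^2$ and all $v\in(0,1)$. Consequently, the competition interface out of every vertex has its asymptotic direction in $\Xi$. For every $v\notin\Xi$, exactly one semi-infinite geodesic out of each vertex is directed into the face of $v$.
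\end{theorem}

\begin{remark}
The jump condition for LPP, introduced in \cite{JRS23}, asks for more than Theorem \ref{thm:main}: the jumps across a fixed edge should also be isolated. We do not prove that. We also do not treat weights with atoms.
\end{remark}

\subsection{Methods and related literature}

\subsubsection{Earlier work}
Dense discontinuities were obtained from exact distributions for exponential LPP by Fan and Sepp\"al\"ainen \cite{FS}. The same was then done for Brownian LPP \cite{SS}, the directed landscape \cite{BuSS}, the inverse-gamma polymer \cite{BFS} and the KPZ equation \cite{GRSS}. On the torus there are no discontinuities \cite{DG}.

For general weights the Busemann process was constructed by Janjigian and Rassoul-Agha \cite{JR}. Bates, Fan and Sepp\"al\"ainen \cite{BFS} proved that at positive temperature all edges have the same discontinuities, without deciding whether there are any. Janjigian, Rassoul-Agha and Sepp\"al\"ainen recently proved that the extremal Gibbs measures form a closed and totally ordered set \cite{JRSa}. For LPP they proved that $\Lambda$ is differentiable \cite{JRSb}, adapting \cite{OAI}, and that at most two geodesics from a vertex share a face \cite{JRSc}. These results leave open whether the process has a continuous part.

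\subsubsection{Outline of the proof}
The measure $d_vB^{v+}$ describes where the competition interface \cite{FP,GRSY} goes. We show that at time scale $T$ a typical piece of this measure suffers a lasting split with probability at most $T^{-c}$. This is summable over dyadic scales, so the pieces end up as atoms.

Concentration on the scale $\sqrt T$ confines a polymer of length $T$ to a channel of some width $W$, in which the slope of the free energy is known to within some $\theta$. For typical directions $W\theta\approx\sqrt T$ and $W\le T^{3/4}$, up to small powers of $T$. Put $\varrho=(\theta^2/T)^{1/3}$. The first main step says that a set of sites whose descendants occupy $b$ sites on average survives for time $T$ with probability at most about $b\varrho$. Applied backward in time, it shows that the region opened by a split has mean width at most $W\varrho$. Applied forward in time, it then shows that this region survives with probability at most $W\varrho^2$.

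This must be compared with the mass $\theta$ of the channel. The ratio is $(W^2/T^{3/2})^{1/3}$. It is small unless $W\approx T^{3/4}$, which is exactly what a curved shape function gives. The second main step settles this borderline case. Either the channel holds far fewer disjoint polymers than the bound $W\varrho$ allows, or their abundance forces free energy fluctuations of order at most $T^{1/2-c}$, and then the channel can be narrowed.

The first step raises the weights in a narrow region at a cost governed by the square root of its area. This device goes back to Wehr and Aizenman \cite{WA} and Licea, Newman and Piza \cite{LNP}. Dembin, Elboim and Peled \cite{DEP} used perturbations of this kind to prove coalescence in first-passage percolation. Our region is random and adapted, and it is described by a martingale of the polymer, which makes the effect of the perturbation computable. The second step uses the inequalities of Talagrand \cite{Tal} and Freedman \cite{Fre}. Its conclusion is conditional. An unconditional improvement of the variance bound for rotationally invariant first-passage percolation is proved in \cite{BSS}.

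\subsection{Organization of the paper}
Section \ref{sec:channels} constructs the channels. Sections \ref{sec:labels} and \ref{sec:dich} contain the two main steps, and Section \ref{sec:split} combines them. The theorems are proved in Section \ref{sec:proofs}, which is the only section that uses Appendix \ref{app}.

\subsection{Notation and conventions}
\begin{itemize}[leftmargin=2em]
\item After rescaling the weights, $\beta\in\{1,\infty\}$. From now on $(t,x)$ denotes the vertex $xe_1+(t-x)e_2$, so that a path $X$ has steps $X_{t+1}-X_t\in\{0,1\}$. We write $o=(0,0)$.
\item $F(s,x;t,y)$ is the free energy \eqref{eq:L}, but with the last weight included and the first omitted. It is $-\infty$ if there is no path. The polymer measure is $Q_{(s,x),(t,y)}$. For $\beta=\infty$ it is the point mass at the almost surely unique geodesic. It does not depend on the weights at the endpoints. We abbreviate $Q_{t,y}=Q_{o,(t,y)}$, with expectation $E_{t,y}$.
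\item $\eta>0$ is a small absolute constant, fixed in Section \ref{sec:dich}, and $\ve=\eta/1000$. We fix an integer $q$ with $2^{-q}\le\ve$ and an integer $p>2q$. The large parameter $n$ runs through the powers of two, and
\[T=3pn-1.\]
\item $v_0\in(0,1/8)$ is fixed. The constants $c,C>0$ may depend on $v_0$, on the law of $\omega_0$, and on parameters $A$ that are described as fixed. All estimates are for large $T$.
\item A quantity is \emph{negligible} if it is $O(T^{-j})$ for every $j$, uniformly in the lattice points involved. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We take union bounds over polynomially many events without comment.
\end{itemize}

\section{Channels}\label{sec:channels}

\subsection{Concentration}
Path crossing gives, for $x\le x'$ and $y\le y'$,
\begin{equation}\label{eq:monge}
F(s,x;t,y)+F(s,x';t,y')\ge F(s,x;t,y')+F(s,x';t,y).
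\end{equation}
A \emph{chain} is a sequence of vertices $z_0,\dots,z_k$ at increasing times, and its value is $\sum_iF(z_{i-1};z_i)$. Fix the times and the two endpoints, with total duration $t$. Then
\begin{equation}\label{eq:chain}
0\le F(z_0;z_k)-\max(\text{value})\le k\log(t+1),\qquad
Q_{z_0,z_k}(X\text{ visits a given chain})\le e^{\text{value}-F(z_0;z_k)}.
\end{equation}

Let $f_t(y)=\Ee F(o;t,y)$, interpolated linearly on $[0,t]$. It is concave by \eqref{eq:monge}, and $|f_t|\le Ct$. Put $\varphi_t(v)=f_t(vt)/t$ and $\varphi=\varphi_T$.

We use Talagrand's convex distance inequality \cite{Tal} in the following form. Fix $c>0$. Let $\mathcal A$ be a convex set of configurations of polynomially many weights, and let $\mathcal A'$ be at Euclidean distance at least $T^c$ from $\mathcal A$. Then
\begin{equation}\label{eq:tal}
\Pp(\mathcal A)\,\Pp(\mathcal A')\quad\text{is negligible}.
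\end{equation}
This follows from the inequality for bounded independent variables, after conditioning on the event that all these weights lie in $[-T^{c/2},T^{c/2}]$. That event holds w.o.p.\ by \eqref{eq:H}.

The next lemma is standard; compare \cite{Ale}.

\begin{lemma}\label{lem:conc}
We have $0\le\Lambda-\varphi_t\le Ct^{-1/2+\ve/2}$ on $[0,1]$, with $\Lambda$ extended by continuity. W.o.p.,
\begin{equation}\label{eq:conc}
|F(o;t,y)-t\varphi(y/t)|\le T^\ve\sqrt t\qquad\text{for }1\le t\le T+1,\ 0\le y\le t.
\end{equation}
\end{lemma}

\begin{proof}
$F(o;t,y)$ is a convex and $\sqrt t$-Lipschitz function of the weights. By \eqref{eq:tal}, it is w.o.p.\ within $T^{\ve/3}\sqrt t$ of its median, and hence within $T^{\ve/2}\sqrt t$ of its mean. Use this with $t$ as the large parameter. Together with \eqref{eq:chain} and concavity, it gives
\[
2f_t(y/2)\le f_{2t}(y)\le2f_t(y/2)+Ct^{1/2+\ve/2}.
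\]
Thus $0\le\varphi_{2t}-\varphi_t\le Ct^{-1/2+\ve/2}$. Summing over $t,2t,4t,\dots$ proves the first claim, and \eqref{eq:conc} follows.
\end{proof}

\subsection{Regular directions}
Define a measure on $\{1,\dots,T-1\}$ by
\[
\mu(d)=2f_T(d)-f_T(d-1)-f_T(d+1),
\]
and write $\mu(d,R)=\mu([d-R,d+R])$. Concavity and $|f_T|\le CT$ show that $[v_0T/2,(1-v_0/2)T]$ has mass at most $C$. Call an integer $d\in[v_0T,(1-v_0)T]$ \emph{regular} if, for all powers of two $1\le R\le R'\le v_0T/2$,
\begin{equation}\label{eq:reg}
\mu(d,R')\le T^\ve\frac{R'}R\,\mu(d,R)\qquad\text{and}\qquad
\mu([d,d+R))\wedge\mu((d-R,d])\ge T^{-\ve}\frac RT.
\end{equation}
Let $\Reg$ be the set of regular integers.

\begin{lemma}\label{lem:reg}
$\mu\bigl([v_0T,(1-v_0)T]\setminus\Reg\bigr)\le T^{-\ve/2}$.
\end{lemma}

\begin{proof}
Fix $R\le R'$. Among the points that violate the first inequality, choose a maximal set $\{d_i\}$ with mutual distances greater than $R$. The violating points have mass at most
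\[
\sum_i\mu(d_i,R)\le T^{-\ve}\frac R{R'}\sum_i\mu(d_i,R')\le CT^{-\ve}.
\]
Next cut $[0,T]$ into $O(T/R)$ blocks of $R$ consecutive integers. In each block, the points with $\mu([d,d+R))<T^{-\ve}R/T$ have total mass at most $T^{-\ve}R/T$, as one sees by considering the leftmost of them. The condition on $(d-R,d]$ is symmetric. Now sum over the $O(\log^2T)$ pairs $(R,R')$.
\end{proof}

\subsection{Localization}
Put
\[
\sigma_0=T^{1/2+2\ve},\qquad\sigma_1=T^{1/2-\eta/3}.
\]

\begin{definition}\label{def:channel}
Let $d\in\Reg$, $v=d/T$ and $\sigma\in\{\sigma_0,\sigma_1\}$. The pair $(d,\sigma)$ is a \emph{channel} if, w.o.p.,
\begin{equation}\label{eq:channel}
|F(o;t,y)-t\varphi(y/t)|\le\sigma\qquad\text{whenever }1\le t\le T+1,\ 0\le y\le t,\ |y-vt|\le T^{3/4+\eta/2}.
\end{equation}
Its width $W$ is the least power of two with $W\mu(d,W)\ge\sigma$. We also set
\[
\theta=T^{3\ve}\sigma/W,\qquad\varrho=(\theta^2/T)^{1/3}.
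\]
\end{definition}

By \eqref{eq:conc}, $(d,\sigma_0)$ is always a channel. We denote its width by $W_0$. From \eqref{eq:reg} and the minimality of $W$,
\begin{equation}\label{eq:W}
c\sigma\le W\le2\sqrt{T^{1+\ve}\sigma},\qquad W\mu(d,W)\le4T^\ve\sigma,\qquad\sqrt{\sigma/T}\le\theta\le T^{3\ve}\mu(d,W).
\end{equation}
In particular $W\le W_0\le T^{3/4+2\ve}$ and $1/W\le\varrho\le1$.

With $R=\lceil W\log T\rceil$ and $w_\pm=y-\lfloor vn\rfloor\pm R$, define
\begin{equation}\label{eq:nu}
I^\pm(t,y)=F(t-n,w_\pm;t,y)-F(t-n,w_\pm;t,y-1),\qquad\nu=I^+-I^-+2T^{-2}.
\end{equation}
The field $\nu$ is stationary, and it is positive by \eqref{eq:monge}. The variables $I^\pm(t,y)$ depend only on the weights at times in $(t-n,t]$.

\begin{lemma}\label{lem:channel}
In a channel, $\Ee\nu(t,y)\le\theta$. Fix $A\ge1$ and put $A'=9A+20$. W.o.p., for all $n\le t\le T+1$ and $|y-vt|\le AW$,
\begin{gather}
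Q_{t,y}\bigl(|X_s-vs|>A'W\text{ for some }s\bigr)\le e^{-\sigma},\label{eq:loc}\\
0<F(o;t,y)-F(o;t,y-1)-I^-(t,y)+T^{-2}\le\nu(t,y).\label{eq:sandwich}
\end{gather}
\end{lemma}

\begin{proof}
Let $v'=y/t$, and consider an accessible vertex $(s,v's+u)$ with $|u|\ge(8A+20)W$. By concavity,
\begin{align*}
t\varphi(v')-s\varphi\bigl(v'+\tfrac us\bigr)-(t-s)\varphi\bigl(v'-\tfrac u{t-s}\bigr)
&\ge t\bigl[2\varphi(v')-\varphi\bigl(v'+\tfrac ut\bigr)-\varphi\bigl(v'-\tfrac ut\bigr)\bigr]\\
&=\sum_e\bigl(|u|-\tfrac tT|e-v'T|\bigr)^+\mu(e)\ \ge\ \tfrac12|u|\,\mu(d,|u|/4).
\end{align*}
The right side is at least $10\sigma$. If $|u|\le\frac12T^{3/4+\eta/2}$, then \eqref{eq:channel} and \eqref{eq:chain} show that the polymer visits the vertex with probability at most $e^{-7\sigma}$. For larger $|u|$ the right side is at least $10\sigma_0$, and \eqref{eq:conc} gives the same bound. This proves \eqref{eq:loc}.

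Consequently the polymers to $(t,y)$ and $(t,y-1)$ lie in $[w_-,w_+]$ at time $t-n$, except with probability $e^{-\sigma}$. If both free energies are restricted to such paths, their difference lies in $[I^-,I^+]$ by \eqref{eq:monge}. This proves \eqref{eq:sandwich}.

Finally, with $e=\lfloor vn\rfloor$, concavity of $f_n$ gives
\[
\Ee[I^+-I^-]\le R^{-1}\bigl[f_n(e-R)-f_n(e-2R)-f_n(e+2R)+f_n(e+R)\bigr].
\]
By \eqref{eq:channel} we may replace $f_n$ with $n\varphi(\cdot/n)$, at a cost of $8\sigma/R$. What remains is at most $\mu(d,CR)$. By \eqref{eq:reg} and \eqref{eq:W}, this is at most $CT^{2\ve}(\log T)\sigma/W$.
\end{proof}

\section{Narrow sets of descendants die out}\label{sec:labels}

Fix a channel. Let $\F_a$ be generated by the weights at times $\le a$. A \emph{label} at time $a$ is an $\F_a$-measurable function $m_a:\{0,\dots,a\}\to[0,1]$ that is unimodal, that is, first nondecreasing and then nonincreasing. For $\beta=\infty$ we also require it to take values in $\{0,1\}$. A label is propagated by
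\[
m_s(y)=E_{s,y}[m_a(X_a)],\qquad s\ge a.
\]
Put $P_sf(y)=E_{s,y}[f(X_{s-1})]$. This is a convex combination of $f(y-1)$ and $f(y)$ with $\F_{s-1}$-measurable coefficients. Under every $Q_{t,y}$, the path read backward in time is a Markov chain with the kernels $P_s$. Hence $m_s=P_sm_{s-1}$ is again a label, and $m_s(X_s)$ is a backward martingale under $Q_{t,y}$.

A \emph{family} at time $a$ is a finite collection of labels $m^j_a$, together with $\F_a$-measurable coefficients $c_j\ge0$ that satisfy $\Ee(\sum_jc_j)^2\le T^{10}$. For a quantity $Z$ that depends on the label and the weights, write
\[\av Z=\Ee\sum_jc_jZ^j.\]

\begin{proposition}\label{prop:die}
Let $a+2qn\le t\le T+1$ and $1\le b\le T$. Suppose that a family at time $a$ satisfies, for each fixed $A$,
\begin{equation}\label{eq:narrow}
\sum_{|y-vs|\le AW}\Av{\bigl(1+\nu(s,y)/\theta\bigr)m_s(y)}\le C_A\,b,\qquad a\le s\le t.
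\end{equation}
Then, for each fixed $A$,
\[
\Av{\max_{|y-vt|\le AW}m_t(y)}\le T^{2\ve}b\varrho.
\]
\end{proposition}

\subsection{Perturbing the weights}
Let $\mathsf p$ be the density of $\omega_0$. By \eqref{eq:H}, almost surely $\omega_0$ lies in the open set of points near which $\mathsf p$ is bounded away from zero. We can therefore choose a smooth function $\phi$, compactly supported in this set, with $0\le\phi\le\mathsf p$ and $\Pp(\phi(\omega_0)>0)\ge0.99$. Put
\[
\tau=\phi/\mathsf p\in[0,1],\qquad\xi=-\phi'/\mathsf p,
\]
both equal to zero off the support of $\phi$. Then $\xi(\omega_0)$ is bounded and has mean zero. If $G$ is locally Lipschitz apart from finitely many upward jumps, integration by parts gives
\begin{equation}\label{eq:ibp}
\Ee[\tau(\omega_0)G'(\omega_0)]\le\int\phi\,dG=\Ee[\xi(\omega_0)G(\omega_0)].
\end{equation}
We write $\tau_s(x)=\tau(\omega_{(s,x)})$ and $\xi_s(x)=\xi(\omega_{(s,x)})$.

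Let $L=\lceil\log^2T\rceil$, and choose $c>0$ with $\Pp(\tau(\omega_0)<c)\le0.02$. The probability that some path of $L$ vertices from a given vertex has $\tau<c$ on at least half of its vertices is at most $4^L(0.02)^{L/2}$. This is negligible. Hence, w.o.p.,
\begin{equation}\label{eq:perc}
\textstyle\prod(1-\tau)\le(1-c)^{L/2}\quad\text{along every path of $L$ vertices in }[0,T+1]^2.
\end{equation}

\subsection{One step}

\begin{lemma}\label{lem:step}
Let $t=a+2n\le T+1$. Suppose that a family at time $a$ satisfies \eqref{eq:narrow}, and that $\av1\le\alpha$ with $b\varrho\le\alpha\le Cb$. Then, for each fixed $A\ge1$,
\[
\av M\le C\sqrt{L\alpha b\varrho},\qquad\text{where }M=\max_{|y-vt|\le AW}m_t(y).
\]
\end{lemma}

\begin{proof}
The idea is to raise the weights by a multiple of $m_s$ during the times $(a,a+n]$. If the label survives, this builds a step in the free energy profile at time $t$. The height of such a step is limited by $\nu$, which does not depend on these weights.

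By \eqref{eq:narrow} there is a deterministic integer $y_-\in[vt-(A+1)W,\,vt-AW]$ with
\[\av{m_t(y_-)}\le Cb/W\le Cb\varrho.\]
Let $y_+=\lfloor vt+AW\rfloor$ and $A'=9(A+1)+20$. Let $\mathcal G$ be the event on which \eqref{eq:perc} holds, and on which \eqref{eq:loc} and \eqref{eq:sandwich} hold for $y_-\le y\le y_+$.

\smallskip\noindent\emph{Step 1: the direction of perturbation.} A weight can be moved only at rate $\tau$, so we carry the unused part of the push forward in time. Set $e_a=0$ and
\[
g_s=m_s+P_se_{s-1},\qquad e_s=(1-\tau_s)g_s,\qquad a<s\le a+n.
\]
Then $g_s$ is $\F_{s-1}$-measurable, and
\[
g_s(x)=\sum_{r=a+1}^sE_{s,x}\Bigl[m_r(X_r)\prod_{r\le i<s}\bigl(1-\tau_i(X_i)\bigr)\Bigr].
\]
Thus $0\le e_s\le g_s\le nm_s$ always. On $\mathcal G$ we have $g_s\le(L+1)m_s$, up to a negligible term. Define
\[
\D=\sum_{s=a+1}^{a+n}\ \sum_{|x-vs|\le A'W}g_s(x)\,\tau_s(x)\,\frac{\partial}{\partial\omega_{(s,x)}}.
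\]

Along a path, put $\Sigma=\sum_{s=a+1}^{a+n}(\tau_sg_s)(X_s)$. Since $\tau_sg_s=g_s-e_s$,
\[
\Sigma=\sum_{s=a+1}^{a+n}m_s(X_s)+\Sigma_0,\qquad
\Sigma_0=\sum_{s=a+1}^{a+n}\bigl[P_se_{s-1}(X_s)-e_{s-1}(X_{s-1})\bigr]-e_{a+n}(X_{a+n}).
\]
Work on $\mathcal G$, let $y_-\le y\le y_+$, and ignore negligible terms. By \eqref{eq:loc}, the restriction on $x$ in $\D$ has no effect. Therefore
\[
\D F(o;t,y)=E_{t,y}[\Sigma],\qquad\D m_t(y)=\Cov_{t,y}\bigl(m_a(X_a),\Sigma\bigr).
\]
For $\beta=\infty$ these identities hold almost surely, and both sides of the second one vanish.

The bracketed terms in $\Sigma_0$ are backward martingale differences, and they are orthogonal to the last term. Hence
\[E_{t,y}[\Sigma_0^2]\le\sum_sE_{t,y}[e_s(X_s)^2]\le CL^2T\,m_t(y).\]
Moreover, $\Cov_{t,y}(m_a(X_a),m_s(X_s))=\Var_{t,y}(m_s(X_s))\ge0$ and $\Var_{t,y}(m_a(X_a))\le m_t(y)$. We conclude that
\begin{equation}\label{eq:D}
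|\D F(o;t,y)-nm_t(y)|\le CL,\qquad\D m_t(y)\ge-CL\sqrt T\,m_t(y).
\end{equation}

\smallskip\noindent\emph{Step 2: the observable.} Let $U(y)$ be the positive part of the middle expression in \eqref{eq:sandwich}. Define
\[
K=\frac{\theta b}{\sqrt{\alpha b\varrho}},\qquad
\Psi=\max_{y_-\le y\le y_+}\Bigl[Km_t(y)+\sum_{y_-<x\le y}U(x)m_t(x)\Bigr],\qquad
S=\sum_{y_-<x\le y_+}\nu(t,x)m_t(x).
\]
By \eqref{eq:W}, $T^{-1/2}\le K\le T$. We claim that, almost surely on $\mathcal G$,
\begin{equation}\label{eq:lower}
\D(\Psi\wedge2K)\ge\tfrac n2\bigl((M-S/K)^+\bigr)^2-\tfrac n2m_t(y_-)-CLK\sqrt T.
\end{equation}

Let $y^*$ attain the maximum in $\Psi$. On $\mathcal G$ we have $KM\le\Psi\le Km_t(y^*)+S$, and so $m_t(y^*)\ge(M-S/K)^+$. If $\Psi\ge2K$, then $S\ge K$. In that case the right side of \eqref{eq:lower} is negative and the left side vanishes.

Suppose that $\Psi<2K$. The partial derivatives of $\Psi$ exist almost surely, and they equal those of the term with $y=y^*$. Since $\D I^-(t,x)=0$, \eqref{eq:D} gives
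\[
\D\Psi\ge\sum_{y_-<x\le y^*}\bigl[\D F(o;t,x)-\D F(o;t,x-1)\bigr]m_t(x)-CLK\sqrt T.
\]
The unimodal function $m_t$ has total variation at most $2$. Summation by parts therefore shows that replacing $\D F(o;t,\cdot)$ with $nm_t$ changes the sum by at most $CL$. Finally,
\[
\sum_{y_-<x\le y^*}\bigl[m_t(x)-m_t(x-1)\bigr]m_t(x)\ge\tfrac12m_t(y^*)^2-\tfrac12m_t(y_-)^2.
\]
This proves \eqref{eq:lower}. The negligible terms omitted in \eqref{eq:D} are harmless here, because we may include the bound $\sum_x\nu(t,x)\le T^3$ in the event $\mathcal G$.

\smallskip\noindent\emph{Step 3: integration by parts.} If $\beta=1$, then $\Psi\wedge2K$ is locally Lipschitz in each weight. If $\beta=\infty$ and $g_s(x)>0$, then $m_s(x)=1$. Raising $\omega_{(s,x)}$ can only reroute a geodesic through $(s,x)$, so it can only increase $m_t$. Since $U\ge0$, the function $\Psi\wedge2K$ is then Lipschitz in this weight, apart from finitely many upward jumps.

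In both cases \eqref{eq:ibp} applies to each weight in $\D$, because $c_j$ and $g_s(x)$ do not depend on $\omega_{(s,x)}$. The terms $g_s(x)\xi_s(x)$ are orthogonal under $\av\cdot$. By the Cauchy--Schwarz inequality and \eqref{eq:narrow},
\[
\av{\D(\Psi\wedge2K)}\le2K\Av{\Bigl|\sum_{s,x}g_s(x)\xi_s(x)\Bigr|}
\le CK\sqrt\alpha\,\Av{\sum_{s,x}g_s(x)^2}^{1/2}\le CLK\sqrt{\alpha bT}.
\]
The complement of $\mathcal G$ contributes a negligible amount to each of these averages, since the integrands have polynomially bounded moments.

Now combine this bound with \eqref{eq:lower}. Use $\alpha\le Cb$ and $n\ge cT$, and note that $K\sqrt{\alpha b/T}=b\varrho$ by the definition of $\varrho$. The result is
\[\av{((M-S/K)^+)^2}\le CLb\varrho.\]
Since $\av S\le C\theta b$ by \eqref{eq:narrow},
\[
\av M\le\av S/K+\sqrt{\alpha\cdot CLb\varrho}\le C\sqrt{L\alpha b\varrho}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:die}]
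For $0\le i\le q$, put $t_i=t-2(q-i)n$ and $M_i(A)=\max_{|y-vt_i|\le AW}m_{t_i}(y)$. By \eqref{eq:narrow}, $\av{M_i(A)}\le Cb$. We prove by induction on $i$ that, for each fixed $A\ge1$,
\begin{equation}\label{eq:induct}
\av{M_i(A)}\le CLb\varrho^{1-2^{-i}}.
\end{equation}
The case $i=0$ is clear.

Given $A$, let $A'=9A+20$. Form a new family at time $t_i$ as follows. Restrict each label to $|y-vt_i|\le A'W$, divide it by $M_i(A')$, and multiply its coefficient by $M_i(A')$. Labels with $M_i(A')=0$ are discarded. No product $c_jm^j_s(y)$ increases, so \eqref{eq:narrow} still holds. By \eqref{eq:loc}, $\av{M_{i+1}(A)}$ changes by a negligible amount. Lemma \ref{lem:step} with $\alpha=Cb\min(1,L\varrho^{1-2^{-i}})$ now gives \eqref{eq:induct} for $i+1$.

The case $i=q$ proves the proposition, because $\varrho\ge1/T$ and $2^{-q}\le\ve$.
\end{proof}

\section{Many disjoint polymers force small fluctuations}\label{sec:dich}

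Fix $d\in\Reg$ and $v=d/T$. For $pn\le a\le2pn$, put $t=a+pn-1$ and
\begin{equation}\label{eq:N}
N(a,R)=\sum_w\ \max_{|y-vt|\le R}Q_{t,y}(X_a=w).
\end{equation}
For $\beta=\infty$, this is the number of sites at time $a$ that are used by geodesics from $o$ to the given window at time $t$.

\begin{proposition}\label{prop:dich}
Suppose that $W_0\ge T^{3/4-\eta}$, and that for some $a\in[pn,2pn]$,
\begin{equation}\label{eq:many}
\Pp\bigl(N(a,W_0\log T)\ge T^{1/5}\bigr)\ge T^{-10}.
\end{equation}
Then $(d,\sigma_1)$ is a channel, with probability bounds that are uniform over all such $d$.
\end{proposition}

We assume these hypotheses throughout the section. The notation $Z\lesssim Z'$ means that $Z\le T^{C_0\eta}Z'$ for large $T$, where $C_0$ is an absolute constant. Only finitely many such constants occur, and we fix $\eta$ small in terms of them.

Let $\lambda$ be the average of the two one-sided derivatives of $\varphi$ at $v$. Put $\psi(z)=\varphi(v)+\lambda z-\varphi(v+z)$. Then
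\begin{equation}\label{eq:psi}
\psi(z)\ge cT^{-\ve}z^2\quad\text{if }v+z\in[0,1],\qquad
|\psi'(z)|\lesssim|z|+T^{-1/4}\quad\text{if }|z|\le v_0/4.
\end{equation}
The first bound follows by integrating the second inequality in \eqref{eq:reg}, and from convexity when $|z|>v_0/4$. For the second, \eqref{eq:W} and the hypothesis on $W_0$ give $\mu(d,W_0)\lesssim T^{-1/4}$. The first inequality in \eqref{eq:reg} then gives $\mu(d,R)\lesssim R/T$ for $W_0\le R\le v_0T/4$.

For two vertices with time difference $t'$ and displacement $vt'+u$, define
\[\Fb=F-t'\varphi(v)-\lambda u.\]
This normalization preserves \eqref{eq:chain}. W.o.p., by \eqref{eq:conc},
\begin{equation}\label{eq:Fbar}
|\Fb+t'\psi(u/t')|\le T^\ve\sqrt{t'}.
\end{equation}
We record three consequences, for durations at most $T+1$.
\begin{enumerate}[label=(\alph*)]
\item Always $\Fb\lesssim\sqrt T$.
\item If $t'\ge cT^{1-\eta}$ and $|u|\lesssim T^{3/4}$, then $-\Fb\lesssim\sqrt T$.
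\item If a chain from $o$ has $-\sum\Fb\lesssim\sqrt T$, then each of its vertices $(s,x)$ has $|x-vs|\lesssim T^{3/4}$.
\end{enumerate}
For (c), superadditivity and (a) give $-\Fb(o;s,x)\lesssim\sqrt T$, and then \eqref{eq:psi} applies.

Put $k=\lfloor T^{1/25}\rfloor$.

\subsection{A lower bound that holds everywhere}

\begin{lemma}\label{lem:road}
There are integers $r,e$ and a number $\kappa\ge0$, with $cT/k\le r\le T/k$, $|e-vr|\lesssim r^{3/4}$ and $\kappa\lesssim\sqrt T/k$, such that w.o.p.
\[\Fb(o;r,e)\ge-\kappa.\]
\end{lemma}

The loss $\kappa$ is much smaller than the error $\sqrt r$ in \eqref{eq:Fbar}.

\begin{proof}
Work on the event in \eqref{eq:many}, intersected with \eqref{eq:Fbar}, and write $N=N(a,W_0\log T)$. Let $y(w)$ attain the maximum in \eqref{eq:N}. Define a measure on paths by
\[
\Phi=\sum_wQ_{t,y(w)}\bigl(\,\cdot\cap\{X_a=w\}\bigr).
\]
Its total mass is $N\ge k^5$. For $s\ge a$, the backward Markov property gives
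\begin{equation}\label{eq:flow}
\Phi(X_s=x)=\sum_wQ_{t,y(w)}(X_s=x)\,Q_{s,x}(X_a=w)\le1.
\end{equation}

Let $r_0=\lfloor n/k\rfloor$, $s_i=a+ir_0$, and $\Fb_i=\Fb(s_{i-1},X_{s_{i-1}};s_i,X_{s_i})$ for $1\le i\le k$. Consider the chain that a path visits at the times $0,s_0,\dots,s_k,t$. Discard the paths for which its value falls short of $F(o;t,X_t)$ by more than $\sqrt T$. By \eqref{eq:chain}, they have mass at most $1$. Call the remaining measure $\Phi'$. By (a)--(c), its paths satisfy
\[-\sum_i\Fb_i\lesssim\sqrt T\qquad\text{and}\qquad|X_{s_i}-vs_i|\lesssim T^{3/4}.\]
Hence there is an $i$ with $-\int\Fb_i\,d\Phi'\lesssim N\sqrt T/k$.

Let $r_1=\lfloor T/k^2\rfloor$, and cut $\Z$ into intervals of length $\lceil r_1^{3/4}\rceil$. Group the paths according to the pair of intervals $(I,I')$ that contains $(X_{s_{i-1}},X_{s_i})$. The number of groups is $\lesssim k^3$. The groups of mass less than $k$ therefore have total mass $\lesssim k^4$. By (a), they contribute $\lesssim N\sqrt T/k$ to the integral. The other groups have total mass at least $N/2$. On one of them the average of $\Fb_i$ is thus at least $-\kappa_0$, for a deterministic $\kappa_0\lesssim\sqrt T/k$.

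Let $\pi$ be the normalized law of $(X_{s_{i-1}},X_{s_i})$ on this group. Keep $\pi$ fixed, and consider the convex function
\[\sum_{x,x'}\pi(x,x')\,\Fb(s_{i-1},x;s_i,x')\]
of the weights. At the present configuration, the occupation probabilities of the corresponding mixture of polymer measures form a subgradient. They sum to $r_0$. By \eqref{eq:flow} and the Gibbs property, each is at most $1/k$. So the subgradient has Euclidean norm at most $\sqrt{r_0/k}\le\sqrt T/k$. It follows that the present configuration is at distance at least $T^\ve$ from the convex set
\[
\mathcal A_{i,I,I'}=\Bigl\{\max_{x\in I,\,x'\in I'}\Fb(s_{i-1},x;s_i,x')\le-\kappa_0-T^\ve\sqrt T/k\Bigr\}.
\]
There are at most $T$ possible triples $(i,I,I')$. For one deterministic triple, this distance is therefore at least $T^\ve$ with probability at least $T^{-12}$. By \eqref{eq:tal}, $\Pp(\mathcal A_{i,I,I'})$ is negligible.

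Fix $x_0\in I$ and $x_0'\in I'$. Put
\[z=(s_{i-1}-r_1,\,x_0-\lfloor vr_1\rfloor),\qquad z'=(s_i+r_1,\,x_0'+\lfloor vr_1\rfloor).\]
By \eqref{eq:psi} and \eqref{eq:Fbar}, w.o.p.\ we have $-\Fb\lesssim\sqrt{r_1}\le\sqrt T/k$ from $z$ to each point of $\{s_{i-1}\}\times I$. The same holds from each point of $\{s_i\}\times I'$ to $z'$. Concatenation gives $-\Fb(z;z')\lesssim\sqrt T/k$ w.o.p. Take $(r,e)=z'-z$. The bound on $|e-vr|$ follows from \eqref{eq:psi} and \eqref{eq:Fbar}.
\end{proof}

\subsection{Improved concentration}
Put $J=\lfloor kT^{-\eta}\rfloor$ and $T'=Jr$, so that $cT^{1-\eta}\le T'\le T^{1-\eta}$.

\begin{lemma}\label{lem:better}
If $|y-vT'|\lesssim T^{3/4}$, then w.o.p.\ $|F(o;T',y)-f_{T'}(y)|\lesssim\sqrt T\,k^{-1/20}$.
\end{lemma}

\begin{proof}
Let $J_0=\lfloor k^{3/5}\rfloor$ and $z_j=(T'+jr,\,y+je)$. We first show that, w.o.p.,
\begin{equation}\label{eq:time}
\Fb(o;z_{J_0})-\Fb(o;z_0)\lesssim\sqrt T\,k^{-1/20}.
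\end{equation}
Let $r_2=\lfloor Tk^{-1/10}\rfloor$. Let $z$ be the vertex at time $T'-r_2$ that maximizes $\Fb(o;z)+\Fb(z;z_{J_0})$. By \eqref{eq:chain}, it is enough to bound $\Fb(z;z_{J_0})-\Fb(z;z_0)$.

We have $J_0|e-vr|\lesssim T^{3/4}k^{-3/20}$. By (b) and (c), both pairs $(z,z_0)$ and $(z,z_{J_0})$ thus have deviation $|u|\lesssim T^{3/4}$. In this range, and for $t'\ge r_2$, \eqref{eq:psi} bounds the partial derivatives of $t'\psi(u/t')$:
\[
|\partial_u|\lesssim T^{-1/4}k^{1/10},\qquad|\partial_{t'}|\lesssim T^{-1/2}k^{1/5}.
\]
The two durations differ by $J_0r\le Tk^{-2/5}$. Hence \eqref{eq:Fbar} gives
\[
\Fb(z;z_{J_0})-\Fb(z;z_0)\lesssim\sqrt T\bigl(k^{-3/20+1/10}+k^{-2/5+1/5}\bigr)+\sqrt{r_2},
\]
which proves \eqref{eq:time}.

Next consider the i.i.d.\ kernels
\[
(x,x')\mapsto\kappa+\Fb\bigl((i-1)r,\,x+(i-1)e;\ ir,\,x'+ie\bigr),\qquad i\ge1.
\]
Truncate each finite entry to the deterministic interval of length $2T^\ve\sqrt r$ given by \eqref{eq:Fbar}. Then replace each diagonal entry with its positive part. Call the result $\mathsf K_i$. These kernels are still i.i.d. By Lemma \ref{lem:road}, w.o.p.\ no entry that we use has changed.

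Let $H_0$ equal $0$ at $0$ and $-\infty$ elsewhere, and put
\[H_i(x')=\max_x\bigl[H_{i-1}(x)+\mathsf K_i(x,x')\bigr].\]
Since the diagonal entries are nonnegative, $H_{i+1}\ge H_i$ pointwise. Let $x_*=y-Je$. By \eqref{eq:chain}, w.o.p.,
\begin{equation}\label{eq:HF}
\bigl|H_{J+j}(x_*)-(J+j)\kappa-\Fb(o;z_j)\bigr|\le Ck\log T,\qquad0\le j\le J_0.
\end{equation}
Put $\Gamma=H_{J+J_0}(x_*)-H_J(x_*)$, so that $0\le\Gamma\le T^2$ always. By \eqref{eq:time} and $J_0\kappa\lesssim\sqrt T\,k^{-2/5}$, w.o.p.\ $\Gamma\lesssim\sqrt T\,k^{-1/20}$. Write $\Ee_i$ for conditional expectation given $\mathsf K_1,\dots,\mathsf K_i$. By Markov's inequality, w.o.p.\ $\Ee_i\Gamma\lesssim\sqrt T\,k^{-1/20}$ for all $i\le J$.

Now consider the martingale
\[
M_i=\frac1{J_0}\sum_{j=1}^{J_0}\Ee_iH_{J+j}(x_*),\qquad0\le i\le J.
\]
By the truncation, $|M_{i+1}-M_i|\le2T^\ve\sqrt r$. Because the kernels are i.i.d., there are deterministic nondecreasing functionals $V_l$ with $\Ee_iH_{i+l}(x_*)=V_l(H_i)$ for all $i$. Therefore
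\[
M_{i+1}=\frac1{J_0}\sum_{j=1}^{J_0}V_{J+j-i-1}(H_{i+1})
\ge\frac1{J_0}\sum_{j=1}^{J_0}V_{J+j-i-1}(H_i)=M_i-\frac{\Ee_i\Gamma}{J_0}.
\]
A centered variable with values in $[-u_1,u_2]$ has variance at most $u_1u_2$. So, w.o.p., the conditional variances of the increments have sum
\[\lesssim k\sqrt r\,\sqrt T/J_0\lesssim Tk^{-1/10}.\]

Freedman's inequality \cite{Fre} states the following for a martingale whose increments are bounded by $u$. The probability that it moves by at least $x$, while its conditional variances sum to at most $s^2$, is at most $2\exp(-x^2/(2s^2+2ux))$. Here it gives $|M_J-M_0|\lesssim\sqrt T\,k^{-1/20}$ w.o.p.

Finally, $0\le M_J-H_J(x_*)\le\Ee_J\Gamma$. By \eqref{eq:HF}, the distance from $F(o;T',y)$ to a constant is thus w.o.p.\ $\lesssim\sqrt T\,k^{-1/20}$. The same then holds for the distance to its mean.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
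For $t\le T'$, \eqref{eq:channel} with $\sigma=\sigma_1$ follows from \eqref{eq:conc}. Let $T'\le t\le T+1$ and $|y-vt|\le T^{3/4+2\eta}$. We claim that, w.o.p.,
\begin{equation}\label{eq:homog}
|F(o;t,y)-t\varphi_{T'}(y/t)|\le CT^{1/2-\eta/2+\ve}.
\end{equation}
Cut $[0,t]$ into at most $CT^\eta$ intervals of length $T'$ and one shorter interval. Consider two chains at these times: one of maximal value, and the one obtained by rounding down the straight segment from $o$ to $(t,y)$. By (b) and (c), all pieces of both chains have deviation $\lesssim T^{3/4}$.

Compare each piece, of duration $t'$ and displacement $y'$, with $t'\varphi_{T'}(y'/t')$. By Lemma \ref{lem:better}, the full pieces have total error $\lesssim T^{1/2-1/500}$. By Lemma \ref{lem:conc}, the short piece has error at most $CT^\ve\sqrt{T'}$. The first chain and the concavity of $\varphi_{T'}$ give the upper bound in \eqref{eq:homog}. The second chain gives the lower bound, since rounding costs at most $C$ per piece.

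Taking $t=T$ and expectations, we find that $|\varphi-\varphi_{T'}|\le CT^{-1/2-\eta/2+\ve}$ within distance $\frac12T^{-1/4+2\eta}$ of $v$. If $t\ge T'$ and $|y-vt|\le T^{3/4+\eta/2}$, then $y/t$ lies in this range. We may thus replace $\varphi_{T'}$ with $\varphi$ in \eqref{eq:homog}, and \eqref{eq:channel} follows.
\end{proof}

\section{The splitting estimate}\label{sec:split}

For $2pn\le s\le3pn$ and $0<y<s$, let $\delta(s,y)\in[0,1]$ be the total variation distance between the laws of $X_{pn}$ under $Q_{(1,0),(s,y)}$ and under $Q_{(1,1),(s,y)}$. It measures the failure of two polymers from adjacent sites to coalesce by time $pn$.

\begin{lemma}\label{lem:coal}
For each $d\in\Reg$ there is a channel $(d,\sigma)$ such that, for each fixed $A$ and all $2pn\le s\le3pn$,
\[
\sum_{|y-vs|\le AW}\Ee\Bigl[\bigl(1+\nu(s,y)/\theta\bigr)\delta(s,y)\Bigr]\le T^{-\eta/5}\,\frac\theta\varrho.
\]
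\end{lemma}

\begin{proof}
Take any channel $(d,\sigma)$, and put $a=s-pn$. In the term with index $y$, apply the reflection $(r,x)\mapsto(s-r,y-x)$. It preserves the law of the weights and maps paths to paths. It turns $\delta(s,y)$ into the total variation distance between the laws of $X_a$ under $Q_{s-1,y}$ and $Q_{s-1,y-1}$. It turns $1+\nu(s,y)/\theta$ into a variable $\zeta$ that does not depend on $y$ and is a function of the weights at times in $[0,n)$. We have $\Ee\zeta\le2$ and $\Ee\zeta^2\le T^4$.

Each function $y\mapsto Q_{s-1,y}(X_a=w)$ is unimodal, so its total variation over a window is at most twice its maximum there. The sum in the lemma is therefore at most $\Ee[\zeta N(a,(A+1)W)]$.

Apply Proposition \ref{prop:die} to the labels $\ind_{\{w\}}$, $0\le w\le a$, each with coefficient $\zeta$. These labels sum to $1$ at all later times, and $\zeta$ is independent of $\nu(s',y)$ for $s'\ge a$. So \eqref{eq:narrow} holds with $b=W$, and
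\begin{equation}\label{eq:count}
\Ee[\zeta N(a,(A+1)W)]\le T^{2\ve}W\varrho=T^{3\ve}\Bigl(\frac{\sigma W^2}{T^2}\Bigr)^{1/3}\frac\theta\varrho.
\end{equation}
There are three cases.

\smallskip\noindent\textbf{Case 1: $W_0<T^{3/4-\eta}$.} Take $\sigma=\sigma_0$. The factor in front of $\theta/\varrho$ in \eqref{eq:count} is at most $T^{4\ve-2\eta/3}$.

\smallskip\noindent\textbf{Case 2: $W_0\ge T^{3/4-\eta}$, and \eqref{eq:many} holds for some $a\in[pn,2pn]$.} By Proposition \ref{prop:dich} we may take $\sigma=\sigma_1$. By \eqref{eq:W}, $\sigma W^2\le4T^{1+\ve}\sigma_1^2$. The factor is then at most $T^{4\ve-2\eta/9}\le T^{-\eta/5}$.

\smallskip\noindent\textbf{Case 3: $W_0\ge T^{3/4-\eta}$, and \eqref{eq:many} fails for all $a\in[pn,2pn]$.} Take $\sigma=\sigma_0$. Since $N\le T$, the Cauchy--Schwarz inequality gives $\Ee[\zeta N(a,(A+1)W)]\le3T^{1/5}$. On the other hand, $\theta/\varrho=(\theta T)^{1/3}\ge T^{1/4}$ by \eqref{eq:W}.
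\end{proof}

\begin{proposition}\label{prop:split}
Suppose that a family at time $2pn$ satisfies, almost surely,
\begin{equation}\label{eq:dominated}
\sum_jc_jm^j_s(y)\le\delta(s,y)\qquad\text{for }2pn\le s\le3pn,\ 0<y<s.
\end{equation}
Then
\[
\Av{\max_{d\in\Reg}m_{3pn}(d+1)}\le T^{-\eta/6},
\]
where an empty maximum is zero. The same holds if the labels are propagated by polymers from $(1,1)$ instead of $o$.
\end{proposition}

\begin{proof}
For each $d\in\Reg$, take the channel given by Lemma \ref{lem:coal}. Proposition \ref{prop:die} applies with $b=T^{-\eta/5}\theta/\varrho$. By translation it also applies to the root $(1,1)$. Together with \eqref{eq:W}, it gives
\[
\Av{\max_{|d'-d|\le W}m_{3pn}(d'+1)}\le T^{2\ve-\eta/5}\theta\le T^{5\ve-\eta/5}\mu(d,W).
\]
From the intervals $[d-W,d+W]$, select a minimal cover of $\Reg$. No point lies in more than two of the selected intervals, so their masses sum to at most $C$. Summing over the cover completes the proof.
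\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

For $t\ge1$ and $0\le y\le t$, put
\[
D_t(y)=F(1,1;t,y)-F(1,0;t,y).
\]
By \eqref{eq:monge}, this is nondecreasing in $y$, from $-\infty$ to $+\infty$. By translation invariance,
\begin{equation}\label{eq:mass}
\Ee\bigl[D_{3pn}(d+1)-D_{3pn}(d)\bigr]=\mu(d).
\end{equation}

\subsection{Positive temperature}
Let $\beta=1$. Given the weights, the competition interface is the Markov chain $Y$, with law $P^\omega$, defined as follows. It starts at $Y_1=0$. If $Y_s=z$, then $Y_{s+1}=z$ with probability $Q_{s+1,z+1}(X_s=z+1)$, and otherwise $Y_{s+1}=z+1$. It satisfies the duality
\begin{equation}\label{eq:dual}
P^\omega(Y_t<y\mid Y_s=z)=Q_{t,y}(X_s>z),\qquad s\le t.
\end{equation}
For $t=s+1$ this is the definition. The general case follows by induction, from
\[
P^\omega(Y_{t+1}<y\mid Y_s)=E^\omega\bigl[Q_{t+1,y}(X_t>Y_t)\mid Y_s\bigr]=\sum_wQ_{t+1,y}(X_t=w)\,P^\omega(Y_t<w\mid Y_s).
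\]
In particular, $P^\omega(Y_t<y)=Q_{t,y}(X_1=1)$. This is the logistic function evaluated at $D_t(y)+\omega_{(1,1)}-\omega_{(1,0)}$. Hence \eqref{eq:mass} gives
\begin{equation}\label{eq:Ylaw}
\Ee P^\omega(Y_{3pn}=d)\le\mu(d).
\end{equation}

Let $\Pi$ be a Gibbs measure. Put $G_s(\Pi)=\Pi(X_s>Y_s)$, where only $X$ is integrated out. On the times up to $t$, the measure $\Pi$ is a mixture of the measures $Q_{t,y}$. By \eqref{eq:dual}, $G_s(\Pi)$ is therefore a bounded $P^\omega$-martingale. Its mean is $\Pi(X_1=1)$. For the same reason, simultaneously for all $\Pi$,
\begin{equation}\label{eq:chi}
|G_{2pn}(\Pi)-G_{pn}(\Pi)|\le\chi_n:=\max_y\bigl|P^\omega(Y_{3pn}<y\mid Y_{2pn})-P^\omega(Y_{3pn}<y\mid Y_{pn})\bigr|.
\end{equation}

\begin{lemma}\label{lem:sum}
For almost every $\omega$, $P^\omega$-almost surely $\sum_n\chi_n<\infty$, where $n$ runs through the powers of two.
\end{lemma}

\begin{proof}
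Let $Y'$ be a copy of $Y$ that agrees with it up to time $pn$ and then moves independently. For $z<z'$, take the label $\ind_{(z,z']}$ at time $2pn$, with coefficient $2P^\omega(Y_{2pn}=z,\,Y'_{2pn}=z')$. Put $U_s(y)=P^\omega(Y_s<y\mid Y_{2pn})$, and define $U_s'(y)$ in the same way from $Y'$. By \eqref{eq:dual}, the label indexed by the two positions evolves into $|U_s-U_s'|$.

We check \eqref{eq:dominated}. Given $Y_{pn}$, the variables $U_s(y)$ and $U'_s(y)$ are independent, lie in $[0,1]$, and have mean $u=Q_{s,y}(X_{pn}>Y_{pn})$. Hence
\[E^\omega|U_s(y)-U'_s(y)|\le E^\omega[2u(1-u)].\]
Let $h(w)=P^\omega(Y_{pn}<w)=Q_{pn,w}(X_1=1)$, and let $X,X'$ be independent with law $Q_{s,y}$. Then
\begin{align*}
E^\omega[2u(1-u)]=E\bigl|h(X_{pn})-h(X'_{pn})\bigr|
&\le2E_{s,y}\bigl|h(X_{pn})-Q_{s,y}(X_1=1)\bigr|\\
&=4\,Q_{s,y}(X_1=0)\,Q_{s,y}(X_1=1)\,\delta(s,y)\le\delta(s,y).
\end{align*}
The last equality is Bayes' formula. So Proposition \ref{prop:split} applies to this family.

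Let $t=3pn$. Compare an arbitrary $y$ with $d+1$, where $d$ is the largest regular integer below $y$, or with $0$ if there is none. This gives
\[
\max_y|U_t(y)-U'_t(y)|\le\max_{d\in\Reg}|U_t(d+1)-U'_t(d+1)|+P^\omega(Y_t\notin\Reg\mid Y_{2pn})+P^\omega(Y'_t\notin\Reg\mid Y'_{2pn}).
\]
Let $\mathcal E_n=\{4v_0\le Y_{pn}/(pn)\le1-4v_0\}$. Both $Y_s$ and $s-Y_s$ are nondecreasing, so on $\mathcal E_n$ we have $Y_t,Y'_t\in[v_0T,(1-v_0)T]$. By Jensen's inequality, Proposition \ref{prop:split}, \eqref{eq:Ylaw} and Lemma \ref{lem:reg},
\[
\Ee E^\omega[\chi_n\ind_{\mathcal E_n}]\le T^{-\eta/6}+2T^{-\ve/2}.
\]
Hence $\sum_n\chi_n\ind_{\mathcal E_n}<\infty$ almost surely, for every rational $v_0$.

It remains to see that $Y_s/s$ stays away from $0$ and $1$. Let $\Pi^{v+}$ be as in Theorem \ref{thm:Apos}. On the event $\{\liminf Y_s/s=0\}$, the martingale $G_s(\Pi^{v+})$ must converge to $1$. This event thus has probability at most $\Pi^{v+}(X_1=1)$, which tends to $0$ as $v\searrow0$. The other endpoint is symmetric.
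\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Fix $\omega$ as in Lemma \ref{lem:sum}. We first recall why the extremal Gibbs measures are totally ordered, as in \cite{JRSa}, and check that they separate.

An extremal $\Pi$ has trivial tail. It is therefore the weak limit of $Q_{t,y_t}$ along a $\Pi$-typical path $(y_t)$. Let $\Pi\ne\Pi'$ be extremal. After exchanging them if necessary, $y_t\le y'_t$ for infinitely many $t$. By \eqref{eq:monge}, their marginals at each time $s$ then have a monotone likelihood ratio. We write $\Pi\prec\Pi'$.

The two measures are mutually singular, and they have the same law of the past given $X_s$. So the total variation distance between their marginals tends to $1$. By the monotone likelihood ratio, it is attained on a set $\{X_s>z_s\}$. Thus
\begin{equation}\label{eq:separate}
\Pi(X_s>z)\le\Pi'(X_s>z)\ \text{ for all }s,z,\qquad\lim_{s\to\infty}\max_z\ \Pi(X_s>z)\,\Pi'(X_s\le z)=0.
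\end{equation}

By \eqref{eq:chi} and Lemma \ref{lem:sum}, $P^\omega$-almost surely $G_{pn}(\Pi)$ converges to a limit $G(\Pi)$, uniformly in $\Pi$. By \eqref{eq:separate}, $G$ is nondecreasing, and $G(\Pi)(1-G(\Pi'))=0$ whenever $\Pi\prec\Pi'$.

Let $n_0$ be the first power of two with $\sum_{n\ge n_0}\chi_n<1/2$. Let $\mathcal U$ be the set of extremal $\Pi$ with $G_{pn_0}(\Pi)>1/2$. It is an upper set for $\prec$, and it is determined by $(n_0,Y_{pn_0})$. So it takes only countably many values $\mathcal U_1,\mathcal U_2,\dots$, with probabilities $a_1,a_2,\dots$ that sum to $1$.

If $G(\Pi)\in\{0,1\}$, then $G(\Pi)=\ind\{\Pi\in\mathcal U\}$. If $0<G(\Pi)<1$, then $G=1$ above $\Pi$ and $G=0$ below $\Pi$. In that case $\Pi$ is the least element of $\mathcal U$ or the greatest element of its complement. Hence, for all but countably many extremal $\Pi$,
\[
\Pi(X_1=1)=E^\omega G(\Pi)=\sum_ia_i\ind\{\Pi\in\mathcal U_i\}.
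\]
The sets $\mathcal U_i$ are nested. Let $b_i$ be the sum of the $a_j$ with $\mathcal U_j\supsetneq\mathcal U_i$. The last sum is at least $b_i+a_i$ if $\Pi\in\mathcal U_i$, and at most $b_i$ otherwise. It therefore avoids the intervals $(b_i,b_i+a_i)$. These are disjoint subintervals of $[0,1]$ of total length $1$.
\end{proof}

\subsection{Zero temperature}
Let $\beta=\infty$, and let $\gamma$ be a geodesic from $(1,1)$. Along $\gamma$, the function $F(1,1;\cdot)$ grows by exactly the weights collected, while $F(1,0;\cdot)$ grows by at least that much. So $D_s(\gamma_s)$ is nonincreasing in $s$. Let $\mathcal V$ be the set of finite limits $\lim_sD_s(\gamma_s)$ over all semi-infinite geodesics $\gamma$ from $(1,1)$.

\begin{lemma}\label{lem:zero}
Almost surely, the closure of $\mathcal V$ has Lebesgue measure zero.
\end{lemma}

\begin{proof}
Say that a geodesic $\gamma$ from $(1,1)$ \emph{drops} if $D_{2pn}(\gamma_{2pn})<D_{pn}(\gamma_{pn})$. Use the root $(1,1)$ and the labels $\ind_{\{w\}}$ at time $2pn$. Give a label the coefficient $1$ if the geodesic to $(2pn,w)$ drops, and $0$ otherwise.

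If the geodesic $\gamma$ to $(s,y)$ drops, then $D_s(y)<D_{pn}(\gamma_{pn})$. The geodesic from $(1,0)$ to $(s,y)$ then avoids $(pn,\gamma_{pn})$, because otherwise these two values would be equal. Hence $\delta(s,y)=1$, and \eqref{eq:dominated} holds. Proposition \ref{prop:split} and the Borel--Cantelli lemma now show that, almost surely, for all large $n$,
\begin{equation}\label{eq:nodrop}
\text{no geodesic from $(1,1)$ to a vertex $(3pn,d+1)$ with $d\in\Reg$ drops.}
\end{equation}

For $\ell\in\R$, let $Y_t(\ell)$ be the largest $y$ with $D_t(y)\le\ell$. By \eqref{eq:mass}, the set $\{\ell:Y_{3pn}(\ell)=d\}$ has expected Lebesgue measure $\mu(d)$. By Lemma \ref{lem:reg}, almost surely, almost every $\ell$ satisfies $Y_{3pn}(\ell)\in[v_0T,(1-v_0)T]\setminus\Reg$ for only finitely many $n$. We take this statement and \eqref{eq:nodrop} for all rational $v_0$.

By Theorems \ref{thm:A}(iv) and \ref{thm:Azero}(i), for each $\ell$ the ratio $Y_t(\ell)/t$ eventually stays in a compact subset of $(0,1)$. So for almost every $\ell$ the following holds: for all large $n$, the geodesic $\gamma^n$ from $(1,1)$ to $(3pn,Y_{3pn}(\ell)+1)$ does not drop. Fix such an $\ell$.

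Along $\gamma^n$ we have $D_s(\gamma^n_s)>\ell$. Conversely, any geodesic $\gamma$ from $(1,1)$ with $D_{3pn}(\gamma_{3pn})>\ell$ lies weakly to the right of $\gamma^n$, by the uniqueness of geodesics. This applies in particular to $\gamma^{2n}$. With $\ell_n=D_{pn}(\gamma^n_{pn})$, we obtain for large $n$
\[
\ell<\ell_n=D_{2pn}(\gamma^n_{2pn})\le D_{2pn}(\gamma^{2n}_{2pn})=\ell_{2n}.
\]
So there is an $\ell'>\ell$ with $\ell_n\ge\ell'$ for all large $n$.

A semi-infinite geodesic whose limit exceeds $\ell$ lies weakly to the right of every $\gamma^n$. Its limit is therefore at least $\ell'$, and so $(\ell,\ell')\cap\mathcal V=\varnothing$. Only countably many points of $\overline{\mathcal V}$ are isolated from the right. Hence almost every $\ell$ lies outside $\overline{\mathcal V}$.
\end{proof}

\subsection{The Busemann process}
Write $\Delta^{v\pm}(x)=B^{v\pm}(x+e_1,x+e_2)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
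We claim that the range of $v\mapsto\Delta^{v\pm}(0)$ is almost surely a null set. For $\beta=1$ this follows from Theorems \ref{thm:gibbs} and \ref{thm:Apos}.

For $\beta=\infty$, put $D^{v\pm}=\Delta^{v\pm}(0)-\omega_{e_1}+\omega_{e_2}$. For rational $v$, Theorem \ref{thm:Azero} gives a semi-infinite geodesic from $e_1$ that is directed into the face of $v$. It also shows that $D^{v\pm}$ is the limit of $D_s$ along this geodesic. Thus $D^{v\pm}\in\mathcal V$. By one-sided continuity, $D^{v\pm}\in\overline{\mathcal V}$ for every $v$. The claim now follows from Lemma \ref{lem:zero}.

By translation, the claim holds at every vertex. By \eqref{eq:recover}, $B^{v\pm}(x,x+e_i)$ is a monotone Lipschitz function of $\Delta^{v\pm}(x)$. It is thus monotone in $v$ and has a null range. For a monotone function, the interval between two of its values is covered by its range and its closed jump intervals. If the range is null, every increment therefore equals the sum of the jumps. This proves the theorem for edges, and additivity gives it for all $x$ and $y$.
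\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dense}]
By the ergodic theorem and Theorem \ref{thm:A}, almost surely, for all rational $v$ the averages of $\Delta^{v+}$ along each antidiagonal converge to $-\Lambda'(v+)$. If $\Xi$ misses an open interval, then $B^{v+}$ is constant on it by Theorem \ref{thm:main}. So $\Lambda$ is affine there.

If $\Lambda$ is differentiable at $v$, squeeze $v$ between rationals. Monotonicity shows that the averages of both $\Delta^{v-}$ and $\Delta^{v+}$ converge to $-\Lambda'(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ties}]
If $B^{v\pm}(0,e_1)=B^{v\pm}(0,e_2)$, then $\omega_{e_2}-\omega_{e_1}=D^{v\pm}$. All the numbers $D^{v\pm}$ lie in the closure of the countable set
\[\Bigl\{\lim_{t\to\infty}D_t(\lfloor vt\rfloor):v\in(0,1)\text{ rational}\Bigr\}.\]
This closure is a null set, by Lemma \ref{lem:zero} and the proof of Theorem \ref{thm:main}. It is determined by the weights at times $\ge2$, so it is independent of $\omega_{e_2}-\omega_{e_1}$. Since this difference has a density, the equality almost surely fails for all $v$ and both signs. The same holds at every vertex. The remaining statements follow from Theorem \ref{thm:Azero}(ii) and (iii).
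\end{proof}

\appendix
\section{Known properties of the Busemann process}\label{app}

All the results below hold under \eqref{eq:H}. Vertices are written in the original coordinates of $\Z^2$, and $\Delta^{v\pm}(x)=B^{v\pm}(x+e_1,x+e_2)$.

\begin{theorem}[{\cite{JR,BFS,JRSa} for $\beta<\infty$; \cite[Theorems 3.4 and 3.5]{JRSc} for $\beta=\infty$}]\label{thm:A}
The Busemann process is a translation covariant function of the weights. It has the following properties, where {\rm(i)}, {\rm(ii)} and {\rm(iv)} hold on a single event of full probability.
\begin{enumerate}[label={\rm(\roman*)}]
\item $B^{v\pm}(x,y)+B^{v\pm}(y,z)=B^{v\pm}(x,z)$, and
\begin{equation}\label{eq:recover}
\begin{aligned}
B^{v\pm}(x,x+e_1)&=\omega_x+\beta^{-1}\log\bigl(1+e^{-\beta\Delta^{v\pm}(x)}\bigr),\\
B^{v\pm}(x,x+e_2)&=\omega_x+\beta^{-1}\log\bigl(1+e^{\beta\Delta^{v\pm}(x)}\bigr).
\end{aligned}
\end{equation}
For $\beta=\infty$ the last terms are the negative and positive parts of $\Delta^{v\pm}(x)$.
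\item $\Delta^{v-}(x)$ and $\Delta^{v+}(x)$ are the left-continuous and right-continuous versions of one nondecreasing function of $v$.
\item $\Ee\Delta^{v\pm}(x)=-\Lambda'(v\pm)$.
\item $\Delta^{v\pm}(x)\to-\infty$ as $v\searrow0$, and $\Delta^{v\pm}(x)\to\infty$ as $v\nearrow1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{JR,JRSa}]\label{thm:Apos}
Let $\beta<\infty$. Let $\Pi^{v\pm}$ be the law of the Markov chain from the origin that steps from $x$ to $x+e_1$ with probability $(1+e^{-\beta\Delta^{v\pm}(x)})^{-1}$, and otherwise to $x+e_2$. Almost surely, for all $v$ and both signs, $\Pi^{v\pm}$ is an extremal Gibbs measure. Under it, all limiting directions of the path lie in a compact subset of $(0,1)$ that depends only on $v$.
\end{theorem}

The statement about directions is from \cite{JR}. Extremality for all $v$ at once combines two results of \cite{JRSa}: the Gibbs measures generated by covariant cocycles are extremal, and the set of extremal Gibbs measures is closed.

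\begin{theorem}[{\cite[Theorems 3.4 and 3.5, Remarks 4.4 and 4.5]{JRSc}}]\label{thm:Azero}
Let $\beta=\infty$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For each fixed $v$, almost surely, $B^{v\pm}(x,y)=\lim_t(\mathcal L_{x,z_t}-\mathcal L_{y,z_t})$ for all $x,y$ and every sequence $z_t\to\infty$ directed into the face of $v$.
\item Almost surely the following holds for all $v$. A semi-infinite path that always steps along a smallest increment $B^{v\pm}(x,x+e_i)$ is a geodesic directed into the face of $v$. If $v\notin\Xi$, every semi-infinite geodesic directed into this face is of this form.
\item Almost surely the competition interface out of each vertex $x$ has an asymptotic direction $v$. If $v\notin\Xi$, then $\Delta^{v\pm}(x)=0$.
\end{enumerate}
\end{theorem}

\end{document}
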